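\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem*{T1}{Theorem 1}
\newtheorem*{T2}{Theorem 2}
\newtheorem*{T3}{Theorem 3}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{point}[prop]{}
\newtheorem{Def}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\newtheorem{remark}[prop]{Remark}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Tab}{\mathcal T}
\newcommand{\CC}{\mathbb C}

\title{The Sperner Capacity is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no algorithm decides whether the Sperner capacity of a finite directed graph exceeds $6$. The proof turns an instance of the word problem into a matrix with prescribed zeros. For a non-trivial word this matrix has a completion of rank $6$ over a group algebra, which bounds the capacity. For a trivial word we construct a code that beats the bound. For digraphs on $n$ vertices we also prove that approximating the capacity is NP-hard within $n^{-\epsilon}$ and NEXP-hard within $2^{-n}$. It follows that the threshold problem for the zero-error capacity of a two-state compound channel is undecidable, and that the erasures-only capacity of a discrete memoryless channel cannot be computed in polynomial time.
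\end{abstract}

\maketitle

\section{Introduction}

The rate at which a noisy channel can be used without any error is measured by the Shannon capacity of a graph~\cite{Shannon}. Its extension to directed graphs is the \textit{Sperner capacity} $\Sigma(D)$ of Gargano, K\"orner, Simonyi and Vaccaro~\cite{KS,GKV}. It has been used to solve problems in extremal set theory~\cite{GKV2}, and it governs zero-error transmission over channels whose state is unknown~\cite{NR} as well as decoding without undetected errors~\cite{ACZ,BLS}.

Both capacities are limits over arbitrarily long codes, so their definitions give no way of computing them. There are good upper bounds, due to Lov\'asz~\cite{Lovasz} and Haemers~\cite{Haemers} for graphs and developed in~\cite{Blokhuis,CFGLS,Alon,KPS} for digraphs. Much less is known about the algorithmic problem of deciding whether a capacity exceeds a given value. Alon and Lubetzky~\cite{AL} proved that codes of bounded length can give a very poor approximation, but this excludes only one kind of algorithm. The non-computability result of Boche and Deppe~\cite{BD} concerns channels whose entries are computable real numbers, for which the graph itself cannot be determined. For an explicitly given graph or digraph the problem has, to our knowledge, been known neither to be decidable nor to be NP-hard. In this paper we settle the directed case.

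\begin{T1}
It is undecidable whether a given finite digraph $D$ satisfies $\Sigma(D)>6$. This problem is many-one complete among the recursively enumerable sets.
\end{T1}

A threshold problem can be undecidable for a quantity that is easy to approximate. Our construction is efficient enough to exclude this too.

\begin{T2}
Let $\epsilon>0$. For digraphs $D$ on $n$ vertices, approximating $\Sigma(D)$ is NP-hard within additive error $n^{-\epsilon}$ and NEXP-hard within additive error $2^{-n}$.
\end{T2}

Since $\mathrm{P}\neq\mathrm{NEXP}$, the second statement is an unconditional lower bound. Both theorems carry over to communication problems in which no digraph is mentioned.

\begin{T3}
It is undecidable whether the zero-error capacity of a compound channel with two states exceeds $\log 6$. Given a discrete memoryless channel with rational entries and an integer $b$ in unary, approximating its erasures-only capacity is NP-hard within $1/b$ and NEXP-hard within $2^{-b}$.
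\end{T3}

Two questions remain open. Our digraphs are not symmetric, and we prove nothing about the Shannon capacity of undirected graphs (Remark~\ref{rem undirected}). We also do not decide whether $\Sigma(D)$ can be approximated to any prescribed precision when no limit is put on the running time.

Our use of rank minimization was suggested by the proof by G\"afvert and Chach\'olski~\cite[Section 11]{GC} that the stabilized rank of a two-parameter persistence module is NP-hard. They start with a matrix in which only the diagonal and some zeros are prescribed, and build an object in which a least number of generators equals the least rank of a completion. The hardness of rank minimization~\cite{Peeters} then passes to their invariant. For the capacity, we design zero patterns for which $\Sigma(D)=6$ holds exactly when there is a completion of rank $6$, and the link is a count of generators. The entries of the completion lie in a group algebra, and generators are counted in all tensor powers of the pattern.

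Several other ingredients have precedents. Group relations are encoded by Dowling geometries~\cite{Dowling}, as in the undecidability theorems of K\"uhne and Yashfe~\cite{KY} for matroids. The rank bound is that of~\cite{Haemers,Blokhuis,CFGLS}, and von Neumann algebras were used in such a bound in~\cite{GGL}. The comparison of generating sets with ranks is the linear algebra method for bootstrap percolation~\cite{Kalai,BBMR}. That tensor powers of a small configuration can force global linear structure was shown, for matroids, in~\cite{BGILPS}. The new step is in Sections~\ref{sec gen} and~\ref{sec collapse}, where a derivation of any length is carried out inside a power of one fixed digraph and yields a code with one word more than the rank bound permits.

\subsection*{Organization}
Section~\ref{sec notation} fixes notation and states the results on groups that we quote. In Section~\ref{sec patterns} we prove the rank bound. Section~\ref{sec tables} rewrites the word problem in terms of finite tables, and Section~\ref{sec digraph} assigns a digraph to a table. In Section~\ref{sec gen} we convert generating sets into codes, and in Section~\ref{sec collapse} we construct small generating sets. Theorems 1 and 2 are proved in Section~\ref{sec hardness} and Theorem 3 in Section~\ref{sec channels}.

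\section{Notation \& background}\label{sec notation}

\begin{point}\label{pt codes}
{\bf Codes.} Logarithms are to base $2$. Digraphs are finite and have no loops, and two vertices may be joined by arcs in both directions. Let $D$ be a digraph with vertex set $V$. For words $x,y\in V^m$ we write $x\to y$ if $(x_l,y_l)$ is an arc for at least one $l$. A {\bf Sperner code} is a set $X\subset V^m$ such that $x\to y$ for every ordered pair of distinct words $x,y\in X$. The {\bf Sperner capacity} is
\[\Sigma(D):=\sup\{|X|^{1/m}\ |\ m\geq 1\text{ and }X\subset V^m\text{ is a Sperner code}\}.\]
The Shannon capacity of a graph is the special case in which the arcs are all ordered pairs of distinct non-adjacent vertices.

Adding isolated vertices does not change $\Sigma(D)$, since replacing each of them by a fixed vertex of $D$ preserves all relations $x\to y$.
\end{point}

\begin{point}\label{pt chains}
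{\bf Chains.} A {\bf chain} of length $K$ in $V^m$ is a sequence of words $x^1,\ldots,x^K$ such that $x^s\to x^{s'}$ whenever $s<s'$. A Sperner code, in any order, is a chain.

The converse holds asymptotically, by a standard argument. Given a chain and $t\geq 1$, at least $K^t/(tK)$ of the tuples $(s_1,\ldots,s_t)\in\{1,\ldots,K\}^t$ have the same sum. If $s$ and $s'$ are two different such tuples, then $s_i<s_i'$ for some $i$. The concatenations $x^{s_1}\cdots x^{s_t}$ therefore form a Sperner code of size at least $K^t/(tK)$ in $V^{mt}$. Letting $t$ grow we get $\Sigma(D)\geq K^{1/m}$.

In particular $\Sigma(D)>k$ if and only if some $V^m$ contains a chain of length greater than $k^m$.
\end{point}

\begin{point}\label{pt regular}
{\bf Group algebras.} For a group $\Gamma$, the algebra $\CC[\Gamma]$ acts on the Hilbert space $\ell^2(\Gamma)$ by left convolution. This action commutes with right translations. An element is called {\bf regular} if it acts injectively. Elements $\pm g$ with $g\in\Gamma$ are regular. If $g$ has infinite order, then $g-1$ is regular, because a function fixed by $g$ is constant on the infinite cosets of $\langle g\rangle$ and hence vanishes if it is square summable.
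\end{point}

\begin{point}\label{pt groups}
{\bf The word problem.} Fix a finite presentation of a group $\Gamma_0$. For a word $v$ representing the identity, $\Area(v)$ is the least $A$ such that $v$ is freely equal to a product of $A$ conjugates of relators and their inverses. We use three published results.
\begin{enumerate}
\item By van Kampen's lemma, the conjugating words can be chosen of length $O(|v|+\Area(v))$, where the constant depends on the presentation~\cite[Section 4]{Bridson}.
\item There is a finitely presented group whose set of trivial words is many-one complete among the recursively enumerable sets. This is the Novikov--Boone theorem, applied to a universal machine~\cite[Chapter 12]{Rotman}.
\item For every language $L$ in NP there are a finitely presented group, a polynomial $p$, and a polynomial time map $u\mapsto v(u)$ such that $u\in L$ if and only if $v(u)$ is trivial, and in that case $\Area(v(u))\leq p(|u|)$. The same holds for $L$ in NEXP with the bound $2^{p(|u|)}$. These are cases of the theorem of Sapir, Birget and Rips~\cite[Theorem 1.3]{SBR}, which simulates a non-deterministic machine with time function $f$, for $f^4$ superadditive, by a group with Dehn function equivalent to $f^4$.
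\end{enumerate}
\end{point}

\section{Patterns and their completions}\label{sec patterns}

\begin{Def}
A {\bf pattern} consists of a finite set of rows, a finite set of columns, a relation $r\perp c$ between rows and columns, and a set $V$ of {\bf pivots}. A pivot is a pair $(r,c)$, and it is required that $r\not\perp c$. The {\bf digraph of the pattern} has vertex set $V$ and an arc from $(r,c)$ to $(r',c')$ whenever $r\perp c'$.

A {\bf completion of rank $k$} over a group $\Gamma$ assigns a vector $\phi_r\in\CC[\Gamma]^{1\times k}$ to every row and a vector $\psi_c\in\CC[\Gamma]^{k\times 1}$ to every column, in such a way that $\phi_r\psi_c=0$ if $r\perp c$ and $\phi_r\psi_c$ is regular if $(r,c)$ is a pivot.
\end{Def}

\begin{example}
Take the vertices of a graph as both rows and columns, let $\perp$ be adjacency, and let the pivots be the diagonal pairs. A completion over the trivial group is a complex matrix of rank at most $k$ with non-zero diagonal and with zeros on the edges. Apart from the choice of field, this is the rank minimization problem used in~\cite{Peeters,GC}.
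\end{example}

\begin{prop}\label{prop rank}
If a pattern has a completion of rank $k$, then its digraph $D$ satisfies $\Sigma(D)\leq k$.
\end{prop}
\begin{proof}
Let $x^1,\ldots,x^K$ be a chain in $V^m$ and write $x^s_l=(r^s_l,c^s_l)$. Put $G:=\Gamma^m$, so that $\CC[G]=\CC[\Gamma]^{\otimes m}$. Let $\Phi$ be the $K\times k^m$ matrix with rows $\bigotimes_l\phi_{r^s_l}$ and let $\Psi$ be the $k^m\times K$ matrix with columns $\bigotimes_l\psi_{c^s_l}$. Then
\[(\Phi\Psi)_{s,s'}=\bigotimes_{l=1}^m\phi_{r^s_l}\psi_{c^{s'}_l}.\]
This entry is zero for $s<s'$. For $s=s'$ it is a tensor product $a_1\otimes\cdots\otimes a_m$ of regular elements. Such a product is regular: it is the composition of the operators $1\otimes\cdots\otimes a_l\otimes\cdots\otimes 1$, and each of these is an orthogonal sum of copies of $a_l$. Thus $\Phi\Psi$ is triangular with regular diagonal and acts injectively on $\ell^2(G)^K$. Hence $\Psi\colon\ell^2(G)^K\to\ell^2(G)^{k^m}$ is injective.

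It remains to compare von Neumann dimensions. In the polar decomposition $\Psi=Q|\Psi|$ the operator $Q$ is an isometry, and it commutes with right translations because $\Psi$ does. Let $\xi_1,\ldots,\xi_K$ and $\zeta_1,\ldots,\zeta_{k^m}$ be the indicator functions of the identity in the summands of the source and of the target. Their right translates are orthonormal bases, so
\[K=\sum_i\|Q\xi_i\|^2=\sum_{i,j,g}|\langle Q\xi_i,\zeta_jg\rangle|^2=\sum_{i,j,g}|\langle\xi_ig^{-1},Q^*\zeta_j\rangle|^2=\sum_j\|Q^*\zeta_j\|^2\leq k^m.\]
The claim follows from~\ref{pt chains}.
\end{proof}

\section{Tables}\label{sec tables}

We record an instance of the word problem as a partial multiplication table. Its entries are formal symbols, so it can be written down without deciding any equality in the group.

\begin{Def}
A {\bf table} $\Tab$ consists of a finite set $B$, two distinct elements $1,w\in B$, and a set $T\subset B^3$. We require that $T$ contains $(b,1,b)$ and $(1,b,b)$ for all $b\in B$ and does not contain the triple $\omega:=(w,1,1)$.
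\begin{itemize}
\item A {\bf model} of $\Tab$ is a map $b\mapsto\bar b$ from $B$ to a group, such that $\bar 1$ is the identity, $\bar a\bar b=\bar c$ for all $(a,b,c)\in T$, and $\bar w$ has infinite order.
\item A {\bf move} on a tuple in $B^h$ replaces two consecutive entries $(a,b)$ by $(c,1)$, or $(c,1)$ by $(a,b)$, where $(a,b,c)\in T$.
\item A {\bf collapse} of $\Tab$ is a sequence of moves that turns $(w,1,\ldots,1)\in B^h$ into $(1,\ldots,1)$, for some $h\geq 2$. If it has $q$ moves, its {\bf size} is $h+1+q$.
\end{itemize}
\end{Def}

\begin{prop}\label{prop table}
Fix a finite presentation of a group $\Gamma_0$. From a word $v$ one can compute in polynomial time a table $\Tab_v$ such that:
\begin{enumerate}
\item if $v$ is non-trivial, then $\Tab_v$ has a model,
\item if $v$ is trivial, then $\Tab_v$ has a collapse whose size is bounded by a polynomial in $|v|+\Area(v)$.
\end{enumerate}
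\end{prop}
\begin{proof}
We may assume that $v$ is not the empty word. Let $\Gamma:=\Gamma_0*\langle t\rangle$, and call the generators of $\Gamma$ and their inverses letters. Let $w$ be the word $vtv^{-1}t^{-1}$. Let $\mathcal R$ consist of the relators of $\Gamma_0$, their inverses, and the words $xx^{-1}$ for all letters $x$. Define $B$ to be the set of all prefixes of the words in $\mathcal R\cup\{w\}$, with $1$ standing for the empty word. Note that $B$ contains every letter. Let $T$ consist of the triples
\[(b,1,b),\qquad(1,b,b),\qquad(p,x,px),\qquad(\rho,1,1),\]
where $b\in B$, $x$ is a letter with $px\in B$, and $\rho\in\mathcal R$. Since $w$ is non-empty and does not belong to $\mathcal R$, we have $\omega\notin T$.
\smallskip

\noindent(1):\quad Send each word to its value in $\Gamma$. The element $vtv^{-1}t^{-1}$ is cyclically reduced of length $4$ in the free product, so it has infinite order.
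\smallskip

\noindent(2):\quad By~\ref{pt groups}.(1), polynomially many insertions and deletions of words in $\mathcal R$ turn $v$ into the empty word. The same is then true of $v^{-1}$ and of $w$. Choose $h$ larger than the length of every word occurring on the way. Represent a word by any tuple in $B^h$ that lists its letters in order and is padded with entries $1$.

The moves $(1,b)\leftrightarrow(b,1)$ rearrange the padding freely. With their help, the moves $(p,x)\leftrightarrow(px,1)$ split any element of $B$ into its letters and reassemble it. The moves $(\rho,1)\leftrightarrow(1,1)$ delete and insert elements of $\mathcal R$. Thus splitting $w$ into letters, and each later insertion or deletion, takes a number of moves polynomial in $h$.
\end{proof}

\section{The digraph of a table}\label{sec digraph}

Let $\Tab$ be a table. Consider the sets of symbols
\[Y:=\{y_1,y_2,y_3\},\qquad E:=Y\cup\{z_{12},z_{23},z_{13}\}.\]
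We say that $i$ {\bf occurs} in $y_i$, and that $i$ and $j$ occur in $z_{ij}$. Elements of $B^3$ are written as $\lambda=(\lambda_{12},\lambda_{23},\lambda_{13})$, and we set $\iota:=(1,1,1)$. One should think of the $y_i$ as free variables and of $z_{ij}$ as the difference $y_i-\lambda_{ij}y_j$.

\begin{point}\label{pt pattern}
{\bf The pattern.} Every row has a name and a support in $E$:
\[\begin{array}{l|l|l}
\text{row}&\text{defined for}&\text{support}\\ \hline
[e]&e\in E&\{e\}\\
{[ij,b]}&ij\in\{12,23,13\},\ b\in B&\{y_i,y_j,z_{ij}\}\\
{[\lambda]}&\lambda\in T&\{z_{12},z_{23},z_{13}\}\\
{[\omega]}&&\{z_{12},z_{23},z_{13},y_3\}
\end{array}\]
The rows of the last three kinds are called {\bf rules}. The rules that {\bf hold in} $\lambda\in B^3$ are the three rows $[ij,\lambda_{ij}]$ and, if $\lambda\in T\cup\{\omega\}$, the row $[\lambda]$.

The columns are the elements $e\in E$ and the pairs $(i,\lambda)$ with $i\in\{1,2,3\}$ and $\lambda\in B^3$. The relation $\perp$ consists of the following cases:
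\begin{enumerate}
\item[(P1)] $r\perp e$ if $e\notin\supp r$,
\item[(P2)] $[e]\perp(i,\lambda)$ if $i$ does not occur in $e$,
\item[(P3)] $r\perp(i,\lambda)$ if $r$ is a rule that holds in $\lambda$.
\end{enumerate}
The pivots are the pairs $(r,e)$ with $e\in\supp r$ and the pairs $([y_i],(i,\lambda))$.

We write $D(\Tab)$ for the digraph of this pattern and $V$ for its vertex set. It has $O(|B|^3)$ vertices and is computable from $\Tab$ in polynomial time.
\end{point}

\begin{prop}\label{prop model}
If $\Tab$ has a model, then $\Sigma(D(\Tab))=6$.
\end{prop}
\begin{proof}
By (P1), the six pivots $([e],e)$ form a Sperner code. For the opposite inequality we give a completion of rank $6$ over the group of the model. Index the coordinates by $E$. Let $\phi_{[e]}$ and $\psi_e$ be the standard basis vectors, and set
\begin{align*}
\phi_{[ij,b]}&:=\phi_{[z_{ij}]}-\phi_{[y_i]}+\bar b\,\phi_{[y_j]},\\
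\phi_{[\lambda]}&:=\phi_{[z_{12}]}+\bar\lambda_{12}\phi_{[z_{23}]}-\phi_{[z_{13}]}+(\bar\lambda_{12}\bar\lambda_{23}-\bar\lambda_{13})\phi_{[y_3]}.
\end{align*}
The last coefficient is $0$ for $\lambda\in T$ and $\bar w-1$ for $\lambda=\omega$. This gives the zeros required by (P1), and by~\ref{pt regular} the entries at the pivots $(r,e)$ are regular.

Put $\alpha_i:=1$ and $\alpha_j:=0$ for $j\neq i$. Let $\psi_{(i,\lambda)}$ have the entry $\alpha_j$ at $y_j$ and the entry $\alpha_j-\bar\lambda_{jl}\alpha_l$ at $z_{jl}$. The zeros required by (P2) are present, and the entry at the pivot $([y_i],(i,\lambda))$ is $1$. For the rules $[jl,\lambda_{jl}]$ condition (P3) is immediate. For the rule $[\lambda]$ it is the identity
\[(\alpha_1-\bar\lambda_{12}\alpha_2)+\bar\lambda_{12}(\alpha_2-\bar\lambda_{23}\alpha_3)-(\alpha_1-\bar\lambda_{13}\alpha_3)+(\bar\lambda_{12}\bar\lambda_{23}-\bar\lambda_{13})\alpha_3=0.\]
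Proposition~\ref{prop rank} now applies.
\end{proof}

\section{Generating sets}\label{sec gen}

In this section we reduce the construction of long chains to the construction of small generating sets. Fix $m\geq 1$ and a function $\Lambda\colon Y^m\to B^3$.

\begin{point}\label{pt circuits}
{\bf Circuits.} The elements $(e_0;e_1,\ldots,e_m)$ of $E\times E^m$ are called {\bf cells}. A {\bf corner} of $(e_1,\ldots,e_m)\in E^m$ is a word $(y_{i_1},\ldots,y_{i_m})\in Y^m$ such that $i_l$ occurs in $e_l$ for all $l$.

A {\bf circuit} is a set of cells obtained by fixing all coordinates except the $l$-th and letting that one run through the support of a rule $r$. We require that:
\begin{itemize}
\item if $l\geq 1$, then $r$ holds in $\iota$,
\item if $l=0$, then $r$ holds in $\Lambda(a)$ for every corner $a$ of the fixed word $(e_1,\ldots,e_m)$.
\end{itemize}
The {\bf closure} $\bar S$ of a set $S$ of cells is obtained by repeatedly adding a cell whenever it is the only missing cell of some circuit. We say that $S$ {\bf generates} if $\bar S$ contains all the cells.
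\end{point}

The set $Y\times Y^m$ has $3^{m+1}$ elements and generates. Indeed, the rules $[ij,\Lambda(a)_{ij}]$ give all the cells $(z_{ij};a)$ with $a\in Y^m$. The rules $[ij,1]$, applied to the coordinates $1,\ldots,m$ in turn, give the rest. The next proposition shows that any smaller generating set forces the capacity above $6$.

\begin{prop}\label{prop chain}
If $S$ generates, then $V^{m+1}$ contains a chain of length $6^{m+1}+3^{m+1}-|S|$.
\end{prop}
\begin{proof}
Let $p:=6^{m+1}-|S|$. List the cells outside $S$ as $c^1,\ldots,c^p$ in the order in which they are added. Suppose that $c^s$ is added by means of the circuit $C^s$, given by a coordinate $l$ and a rule $r$. Define the word $x^s\in V^{m+1}$ by
\[x^s_l:=(r,c^s_l),\qquad x^s_j:=([c^s_j],c^s_j)\quad\text{for }j\neq l.\]
The circuit $C^s$ is the product of the supports of the rows appearing in $x^s$.

For every cell $f=(y_{i_0};a)$ with $a=(y_{i_1},\ldots,y_{i_m})\in Y^m$, define the word $x^f\in V^{m+1}$ by
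\[x^f_0:=\big([y_{i_0}],(i_0,\Lambda(a))\big),\qquad x^f_j:=\big([y_{i_j}],(i_j,\iota)\big)\quad\text{for }j\geq 1.\]
We claim that $x^1,\ldots,x^p$, followed by the $3^{m+1}$ words $x^f$ in any order, is a chain. There are three kinds of pairs.
\smallskip

\noindent{\bf $x^s\to x^{s'}$ for $s<s'$:}\quad We have $C^s\subset S\cup\{c^1,\ldots,c^s\}$, so $c^{s'}\notin C^s$. In some coordinate the letter of $c^{s'}$ therefore lies outside the support of the row of $x^s$, and (P1) gives an arc.
\smallskip

\noindent{\bf $x^s\to x^f$:}\quad If $l\geq 1$, then $r$ holds in $\iota$, and (P3) gives an arc in coordinate $l$. Suppose $l=0$. If $a$ is a corner of $(c^s_1,\ldots,c^s_m)$, then $r$ holds in $\Lambda(a)$, and (P3) gives an arc in coordinate $0$. If it is not a corner, then for some $j\geq 1$ the index $i_j$ does not occur in $c^s_j$, and (P2) gives an arc in coordinate $j$.
\smallskip

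\noindent{\bf $x^f\to x^{f'}$ for $f\neq f'$:}\quad Apply (P2) in a coordinate where $f$ and $f'$ differ.
\end{proof}

\section{The case of a collapse}\label{sec collapse}

We now show that a collapse gives a generating set with fewer than $3^{m+1}$ cells, for suitable $m$ and $\Lambda$. The first step is to arrange the collapse as a system of labelled triangles.

\begin{Def}\label{def diagram}
Let $U$ be a finite set and $g\colon U\times U\to B$ a function with $g(u,u)=1$ for all $u$. Write
\[\lambda(u,v,x):=\big(g(u,v),g(v,x),g(u,x)\big),\]
and call the ordered pairs $(u,v)$, $(v,x)$, $(u,x)$ the {\bf sides} of $(u,v,x)$. A set $Z\subset U\times U$ is {\bf saturated} if, whenever $\lambda(u,v,x)\in T$ and two sides of $(u,v,x)$ belong to $Z$, so does the third.

A {\bf diagram} on $U$ consists of such a function $g$ and a set $P$ of $|U|-1$ ordered pairs such that:
\begin{enumerate}
\item $P$ is a spanning tree on $U$ when directions are ignored,
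\item the smallest saturated set containing $P$ contains the three sides of some triple $(u,v,x)$ with $\lambda(u,v,x)=\omega$.
\end{enumerate}
\end{Def}

\begin{prop}\label{prop diagram}
If $\Tab$ has a collapse of size at most $|U|$, then there is a diagram on $U$.
\end{prop}
\begin{proof}
Let the collapse take place in $B^h$. We build $g$ and $P$ in stages, and write $Z$ for the smallest saturated set containing the final $P$. Choose distinct points $p_0,\ldots,p_h$ in $U$ and give $p_i$ the position $i$. Put the pairs $(p_{i-1},p_i)$ in $P$ and label them by the entries of $(w,1,\ldots,1)$.

At every stage we keep a path through points of positions $0,\ldots,h$, whose consecutive pairs belong to $Z$ and are labelled by the current tuple. Suppose the next move, given by $(a,b,c)\in T$, changes the entries $i$ and $i+1$. Let $u,v,x$ be the points of the path in positions $i-1,i,i+1$. We replace $v$ by an unused point $v'$, which gets the position $i$.
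\begin{itemize}
\item For the move $(a,b)\to(c,1)$, put $(v,v')$ in $P$ and set $g(v,v'):=b$, $g(u,v'):=c$, $g(v',x):=1$. Then $\lambda(u,v,v')=(a,b,c)$ and $\lambda(v,v',x)=(b,1,b)$.
\item For the move $(c,1)\to(a,b)$, put $(v',v)$ in $P$ and set $g(v',v):=b$, $g(u,v'):=a$, $g(v',x):=b$. Then $\lambda(u,v',v)=(a,b,c)$ and $\lambda(v',v,x)=(b,1,b)$.
\end{itemize}
In both cases saturation puts $(u,v')$ and $(v',x)$ in $Z$. Each new label is placed on a pair containing $v'$, so no pair is labelled twice. After the last move, add $(p_0,u)$ to $P$ for each unused point $u$, and give the label $1$ to all pairs that have none yet. Then $P$ is a spanning tree.

The points $p_0$ and $p_h$ are never replaced, and all pairs labelled before the last step join positions that differ by at most one. Hence $g(u,p_h)=1$ for every point $u$ of position at most $h-2$. The pairs $(p_i,p_{i+1})$ with $i\geq 1$ have the label $1$, and $\iota\in T$. Downward induction on $i$ therefore gives $(p_i,p_h)\in Z$ for $h-1\geq i\geq 1$. The same induction along the final path, all of whose labels are $1$, gives $(p_0,p_h)\in Z$. Thus $Z$ contains the three sides of $(p_0,p_1,p_h)$, and $\lambda(p_0,p_1,p_h)=(w,1,1)=\omega$.
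\end{proof}

The second step simulates a diagram in a power. We provide one copy of $E$ for every triple of points, and spend almost all the generators on identifying the copies with each other.

\begin{prop}\label{prop small}
Let $d\geq 1$ and let $(g,P)$ be a diagram on $U:=Y^d$. Put $m:=3d$ and define $\Lambda$ on $Y^m=U^3$ by $\Lambda(u,v,x):=\lambda(u,v,x)$. Then some set of at most $3^{m+1}-1$ cells generates.
\end{prop}
\begin{proof}
Split the coordinates $1,\ldots,m$ into three blocks of length $d$, and write cells as $(e;h_1,h_2,h_3)$ with $h_i\in E^d$. Let $N:=3^d$. Define $S$ to consist of:
\begin{enumerate}
\item[(S1)] for $i=1,2,3$, the cells $(y_i;h_1,h_2,h_3)$ in which $h_i\in U$, and the $2d$ letters of the other two blocks belong to $\{y_1,z_{12},z_{13}\}$ and are not all $y_1$,
\item[(S2)] the cells $(z_{12};u,u,u)$ and $(z_{23};u,u,u)$ for $u\in U$,
\item[(S3)] the cells $(z_{12};u,v,v)$ for $(u,v)\in P$.
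\end{enumerate}
Their number is $3N(N^2-1)+2N+(N-1)=3^{m+1}-1$.
\smallskip

\noindent{\bf Identifying the copies.}
Call $\sigma\in E^m$ a {\bf step} if one of its letters, the special one, is $z_{12}$ or $z_{13}$, and all the others belong to $Y$. A step has two corners $a$ and $a'$. For every $e\in E$ the set $\{(e;\sigma),(e;a),(e;a')\}$ is a circuit. Thus if $(e;\sigma)\in\bar S$, then $(e;a)\in\bar S$ if and only if $(e;a')\in\bar S$.

We claim that $(y_i;\sigma)\in\bar S$ whenever the special letter of $\sigma$ lies outside block $i$. Keep block $i$ and the special letter fixed. By (S1), the cell belongs to $S$ for every choice of the remaining $2d-1$ letters in $\{y_1,z_{12},z_{13}\}$. Going through these coordinates one at a time, the rules $[12,1]$ and $[13,1]$ add $y_2$ and $y_3$ to the allowed letters. This proves the claim.

Suppose next that the special letter lies outside the blocks $i$ and $j$. Then $(y_i;\sigma)$ and $(y_j;\sigma)$ belong to $\bar S$. The two corners of $\sigma$ have the same blocks $u_i$ and $u_j$, so the rule $[ij,g(u_i,u_j)]$ holds in both $\Lambda(a)$ and $\Lambda(a')$. Hence $(z_{ij};\sigma)\in\bar S$.

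Any two words in $Y^m$ are joined by a sequence of steps that change only the coordinates in which the words differ. It follows that there are sets $J_i\subset U$ and $Z_{ij}\subset U\times U$ such that, for all $u_1,u_2,u_3\in U$,
\begin{align*}
(y_i;u_1,u_2,u_3)\in\bar S&\iff u_i\in J_i,\\
(z_{ij};u_1,u_2,u_3)\in\bar S&\iff(u_i,u_j)\in Z_{ij}.
\end{align*}

\noindent{\bf Following the diagram.}
A word in $U^3$ is its own only corner. The circuits in coordinate $0$ over such words give the following implications:
\begin{enumerate}
\item[(a)] if $(u,v)\in Z_{ij}$, then $u\in J_i$ if and only if $v\in J_j$,
\item[(b)] if $\lambda(u,v,x)\in T$, then any two of the statements $(u,v)\in Z_{12}$, $(v,x)\in Z_{23}$, $(u,x)\in Z_{13}$ imply the third,
\item[(c)] if $\lambda(u,v,x)=\omega$, then these three statements together imply $x\in J_3$.
\end{enumerate}
By (S2), the sets $Z_{12}$ and $Z_{23}$ contain all pairs $(u,u)$. The triples
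\[\lambda(u,v,v)=\big(g(u,v),1,g(u,v)\big),\qquad\lambda(u,u,v)=\big(1,g(u,v),g(u,v)\big)\]
belong to $T$, so (b) gives $Z_{12}=Z_{13}$ and $Z_{23}=Z_{13}$. This common set is saturated by (b) and contains $P$ by (S3). By the definition of a diagram and (c), the set $J_3$ is not empty.

Applying (a) to the pairs $(u,u)$ we get $J_1=J_2=J_3$. Applying it to the pairs of the spanning tree $P$ we see that this set is all of $U$. Thus $\bar S$ contains $Y\times Y^m$, which generates.
\end{proof}

\section{Undecidability and hardness}\label{sec hardness}

The previous sections combine into the following dichotomy.

\begin{thm}\label{thm table}
Let $\Tab$ be a table.
\begin{enumerate}
\item If $\Tab$ has a model, then $\Sigma(D(\Tab))=6$.
\item Suppose $\Tab$ has a collapse of size at most $N$, and put $M:=3\lceil\log_3N\rceil+1$. Then $V^M$ contains a chain of length $6^M+1$, and
\[\Sigma(D(\Tab))\geq(6^M+1)^{1/M}\geq 6+(3N)^{-7}.\]
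\end{enumerate}
\end{thm}
\begin{proof}
The first statement is Proposition~\ref{prop model}. For the second, put $d:=\lceil\log_3N\rceil$, which is at least $1$. Propositions~\ref{prop diagram}, \ref{prop small} and~\ref{prop chain} give the chain, and~\ref{pt chains} gives the first inequality. For $0\leq x\leq 1$ we have $(1+x)^{1/M}\geq 1+x/(2M)$. With $x=6^{-M}$ this yields
\[(6^M+1)^{1/M}\geq 6+\frac{1}{216^d(6d+2)}\geq 6+3^{-7d}\geq 6+(3N)^{-7},\]
where we used $6d+2\leq 10^d$ and $3^d\leq 3N$.
\end{proof}

\begin{T1}
It is undecidable whether a given finite digraph $D$ satisfies $\Sigma(D)>6$. This problem is many-one complete among the recursively enumerable sets.
\end{T1}
\begin{proof}
By~\ref{pt chains}, the digraphs with $\Sigma(D)>6$ can be enumerated by searching for a chain of length greater than $6^m$ in some $V^m$. Take the group of~\ref{pt groups}.(2). By Proposition~\ref{prop table} and Theorem~\ref{thm table}, a word $v$ is trivial in this group if and only if $\Sigma(D(\Tab_v))>6$.
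\end{proof}

\begin{cor}
There is no computable function $f$ such that every digraph on $n$ vertices with $\Sigma(D)>6$ has a Sperner code of size greater than $6^m$ in $V^m$ for some $m\leq f(n)$.
\end{cor}
\begin{proof}
Otherwise an exhaustive search would decide whether $\Sigma(D)>6$.
\end{proof}

\begin{T2}
Let $\epsilon>0$. For digraphs $D$ on $n$ vertices, approximating $\Sigma(D)$ is NP-hard within additive error $n^{-\epsilon}$ and NEXP-hard within additive error $2^{-n}$.
\end{T2}
\begin{proof}
Let $L$ be a language in NP or in NEXP, and let $u$ be an input. By~\ref{pt groups}.(3) and Proposition~\ref{prop table}, we can compute in polynomial time a table $\Tab$ and an integer $N$ with the following property. If $u\notin L$, then $\Tab$ has a model, and if $u\in L$, then $\Tab$ has a collapse of size at most $N$. For NP the number $N$ is polynomial in $|u|$, and for NEXP so is $\log N$.

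By Theorem~\ref{thm table}, the capacity of $D(\Tab)$ equals $6$ if $u\notin L$ and is at least $6+(3N)^{-7}$ if $u\in L$. Add isolated vertices until $n^{-\epsilon}$, respectively $2^{-n}$, is smaller than $\frac12(3N)^{-7}$. Polynomially many suffice, and the capacity does not change. An approximation within the stated error then decides whether $u\in L$.
\end{proof}

\begin{remark}\label{rem undirected}
The chains of Proposition~\ref{prop chain} use the zeros of the pattern in one direction only. The argument of~\ref{pt chains} turns them into codes, but it finds the arcs from $x$ to $y$ and from $y$ to $x$ in different coordinates. A code for the undirected graph formed by the two-way arcs would need both in the same coordinate. This is the reason why the proof does not apply to the Shannon capacity.
\end{remark}

\section{Channels}\label{sec channels}

In this last section we translate our results using two known connections between channels and the Sperner capacity. We include their short proofs. A channel is a stochastic matrix $W(y|x)$ between finite alphabets, applied independently to the letters of a word. An output word is {\bf reachable} from an input word if it has positive probability. Let $D$ be a digraph with vertex set $V$ and $n$ vertices.

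\begin{point}\label{pt compound}
{\bf Compound channels.} A compound channel with two states is a pair of channels $W_1,W_2$ with the same alphabets. One of them is used for the whole word, and neither the sender nor the receiver knows which. A zero-error code is a set of words such that no output is reachable from two different codewords, whichever states are chosen for the two. The zero-error capacity is the supremum of $\frac1m\log|X|$ over such codes $X$ of length $m$.

Following Nayak and Rose~\cite{NR}, this capacity can be made equal to $\log\Sigma(D)$. Take $V$ as the input alphabet, and as outputs take the pairs $(x,y)\in V^2$ that are not arcs. These include all pairs $(x,x)$. Let $W_1(\cdot|x)$ be uniform on the outputs with first entry $x$, and let $W_2(\cdot|y)$ be uniform on those with second entry $y$. In a fixed state the output determines the input. A word $x$ in state $1$ and a word $y$ in state $2$ have a common output exactly when $x\to y$ fails. The zero-error codes are therefore the Sperner codes.
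\end{point}

\begin{point}
{\bf Erasures only.} Consider a single channel $W$ and a receiver who names a codeword only when the output is reachable from no other codeword. The {\bf erasures-only capacity} $C_{\rm eo}(W)$, also known as the zero-undetected-error capacity, is the supremum of the rates at which the receiver can succeed with average probability tending to $1$.

For $0<\eta\leq 1/n$, define a channel $W_\eta$ from $V$ to $V$ as follows. For $y\neq x$, let $W_\eta(y|x)$ be $0$ if $(x,y)$ is an arc and $\eta$ otherwise. The remaining probability goes to $W_\eta(x|x)$. The lower bound below is essentially due to Ahlswede, Cai and Zhang~\cite{ACZ}, and the upper bound to Bunte, Lapidoth and Samorodnitsky~\cite{BLS}.
\end{point}

\begin{prop}\label{prop eo}
For every Sperner code $X\subset V^\ell$,
\[(1-n\eta\ell)\,\frac{\log|X|}{\ell}\leq C_{\rm eo}(W_\eta)\leq\log\big(\Sigma(D)+n^2\eta\big).\]
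\end{prop}
\begin{proof}
No word of $X$ is reachable from another one, and each is received unchanged with probability at least $1-n\eta\ell$. Treating all other outputs as erasures, we get an erasure channel with input alphabet $X$. A random code over this alphabet achieves every rate below $(1-n\eta\ell)\log|X|$ without undetected errors. This is the lower bound.

For the upper bound let $X'\subset V^m$ be any code. For $I\subset\{1,\ldots,m\}$, let $X'_I$ be the set of codewords $c$ for which some output $y$, differing from $c$ exactly on $I$, is reachable from $c$ and from no other codeword. Suppose that distinct words $c,c'\in X'_I$ agree on $I$, and let $y$ be such an output for $c$. Since $y$ is not reachable from $c'$, there is $l\notin I$ for which $(c'_l,y_l)=(c'_l,c_l)$ is an arc. Thus the words of $X'_I$ with a given restriction to $I$ form a Sperner code on the other coordinates, and $|X'_I|\leq n^{|I|}\Sigma(D)^{m-|I|}$.

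The channel alters exactly the coordinates in $I$ with probability at most $(n\eta)^{|I|}$. The average probability of success, multiplied by $|X'|$, is therefore at most
\[\sum_I(n^2\eta)^{|I|}\,\Sigma(D)^{m-|I|}=\big(\Sigma(D)+n^2\eta\big)^m.\qedhere\]
\end{proof}

\begin{T3}
It is undecidable whether the zero-error capacity of a compound channel with two states exceeds $\log 6$. Given a discrete memoryless channel with rational entries and an integer $b$ in unary, approximating its erasures-only capacity is NP-hard within $1/b$ and NEXP-hard within $2^{-b}$.
\end{T3}
\begin{proof}
The first statement follows from Theorem 1 and~\ref{pt compound}. For the second, take $L$, $u$, $\Tab$ and $N$ as in the proof of Theorem 2, and let $D:=D(\Tab)$. Take $M$ as in Theorem~\ref{thm table}, and put $K:=6^M+1$ and $\delta:=(3N)^{-7}/6$. Then $K$ is polynomial in $N$, and $\frac1M\log K\geq\log 6+\delta$. Choose integers $t$ and $1/\eta$, bounded by a polynomial in $n$ and $N$, such that with $\ell:=tM$ the three numbers
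\[\frac{\log(tK)}{\ell},\qquad n\eta\ell\log n,\qquad n^2\eta\]
are at most $\delta/4$. The channel $W_\eta$ can be written down in polynomial time.

If $u\notin L$, then $\Sigma(D)=6$, and Proposition~\ref{prop eo} gives $C_{\rm eo}(W_\eta)\leq\log 6+\delta/4$. If $u\in L$, then Theorem~\ref{thm table} and~\ref{pt chains} give a Sperner code in $V^\ell$ whose rate lies between $\log 6+3\delta/4$ and $\log n$. Hence $C_{\rm eo}(W_\eta)\geq\log 6+\delta/2$. An approximation with error less than $\delta/8$ separates the two cases. For NP this requires $1/b<\delta/8$ and for NEXP it requires $2^{-b}<\delta/8$, so in both cases $b$ can be taken polynomial in $|u|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACZ} R.~Ahlswede, N.~Cai and Z.~Zhang. Erasure, list, and detection zero-error capacities for low noise and a relation to identification. \emph{IEEE Trans. Inform. Theory} 42, 1996.

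\bibitem{Alon} N.~Alon. On the capacity of digraphs. \emph{European J. Combin.} 19, 1998.

\bibitem{AL} N.~Alon and E.~Lubetzky. The Shannon capacity of a graph and the independence numbers of its powers. \emph{IEEE Trans. Inform. Theory} 52, 2006.

\bibitem{BBMR} J.~Balogh, B.~Bollob\'as, R.~Morris and O.~Riordan. Linear algebra and bootstrap percolation. \emph{J. Combin. Theory Ser. A} 119, 2012.

\bibitem{BGILPS} K.~B\'erczi, B.~Geh\'er, A.~Imolay, L.~Lov\'asz, C.~Padr\'o and T.~Schwarcz. Interaction between skew-representability, tensor products, extension properties, and rank inequalities in matroids. Preprint, 2025.

\bibitem{Blokhuis} A.~Blokhuis. On the Sperner capacity of the cyclic triangle. \emph{J. Algebraic Combin.} 2, 1993.

\bibitem{BD} H.~Boche and C.~Deppe. Computability of the zero-error capacity of noisy channels. Preprint, 2020.

\bibitem{Bridson} M.~R.~Bridson. The geometry of the word problem. In \emph{Invitations to Geometry and Topology}. Oxford University Press, 2002.

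\bibitem{BLS} C.~Bunte, A.~Lapidoth and A.~Samorodnitsky. The zero-undetected-error capacity approaches the Sperner capacity. \emph{IEEE Trans. Inform. Theory} 60, 2014.

\bibitem{CFGLS} A.~R.~Calderbank, P.~Frankl, R.~L.~Graham, W.-C.~W.~Li and L.~A.~Shepp. The Sperner capacity of linear and nonlinear codes for the cyclic triangle. \emph{J. Algebraic Combin.} 2, 1993.

\bibitem{Dowling} T.~A.~Dowling. A class of geometric lattices based on finite groups. \emph{J. Combin. Theory Ser. B} 14, 1973.

\bibitem{GC} O.~G\"afvert and W.~Chach\'olski. Stable invariants for multiparameter persistence. arXiv:1703.03632, 2017.

\bibitem{GGL} L.~Gao, S.~Gribling and Y.~Li. On a tracial version of Haemers bound. \emph{IEEE Trans. Inform. Theory} 68, 2022.

\bibitem{GKV} L.~Gargano, J.~K\"orner and U.~Vaccaro. Sperner capacities. \emph{Graphs Combin.} 9, 1993.

\bibitem{GKV2} L.~Gargano, J.~K\"orner and U.~Vaccaro. Capacities: from information theory to extremal set theory. \emph{J. Combin. Theory Ser. A} 68, 1994.

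\bibitem{Haemers} W.~Haemers. On some problems of Lov\'asz concerning the Shannon capacity of a graph. \emph{IEEE Trans. Inform. Theory} 25, 1979.

\bibitem{Kalai} G.~Kalai. Hyperconnectivity of graphs. \emph{Graphs Combin.} 1, 1985.

\bibitem{KPS} J.~K\"orner, C.~Pilotto and G.~Simonyi. Local chromatic number and Sperner capacity. \emph{J. Combin. Theory Ser. B} 95, 2005.

\bibitem{KS} J.~K\"orner and G.~Simonyi. A Sperner-type theorem and qualitative independence. \emph{J. Combin. Theory Ser. A} 59, 1992.

\bibitem{KY} L.~K\"uhne and G.~Yashfe. On entropic and almost multilinear representability of matroids. Preprint, 2022.

\bibitem{Lovasz} L.~Lov\'asz. On the Shannon capacity of a graph. \emph{IEEE Trans. Inform. Theory} 25, 1979.

\bibitem{NR} J.~Nayak and K.~Rose. Graph capacities and zero-error transmission over compound channels. \emph{IEEE Trans. Inform. Theory} 51, 2005.

\bibitem{Peeters} R.~Peeters. Orthogonal representations over finite fields and the chromatic number of graphs. \emph{Combinatorica} 16, 1996.

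\bibitem{Rotman} J.~J.~Rotman. \emph{An Introduction to the Theory of Groups}. Fourth edition, Springer, 1995.

\bibitem{SBR} M.~V.~Sapir, J.-C.~Birget and E.~Rips. Isoperimetric and isodiametric functions of groups. \emph{Ann. of Math.} 156, 2002.

\bibitem{Shannon} C.~E.~Shannon. The zero error capacity of a noisy channel. \emph{IRE Trans. Inform. Theory} 2, 1956.

\end{thebibliography}

\end{document}
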